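\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,stmaryrd,bm,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bA}{\mathbf A}
\newcommand{\bE}{\mathbf E}
\newcommand{\bG}{\mathbf G}
\newcommand{\be}{\mathbf e}
\newcommand{\bd}{\mathbf d}
\newcommand{\bp}{\mathbf p}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\Iq}{\mathcal A_Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\etaa}{\bm\eta}
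\newcommand{\xii}{\bm\xi}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Dir}{\mathrm{Dir}}
\newcommand{\pt}[1]{\llbracket #1\rrbracket}
\newcommand{\res}{\mathbin{\vrule height 7pt width .3pt depth 0pt\vrule height .3pt width 5pt depth 0pt}}

\title[The sharp gradient $L^p$ estimate]{The sharp gradient $L^p$ estimate\\ for area minimizing currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the optimal exponent in the higher integrability estimate of De Lellis and Spadaro for area minimizing currents close to a plane of multiplicity $Q$. In every dimension and codimension, the density of the excess measure satisfies a weak $L^{Q/(Q-1)}$ bound on the set where it is at most $1$. We deduce the best exponent in Almgren's Lipschitz approximation theorem. The same proof shows that the gradient of a $\Dir$-minimizing $Q$-valued function is in weak $L^{2Q/(Q-1)}$. An example shows that, in a curved ambient manifold and for $Q\geq3$, the restriction on the size of the density cannot be removed.
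\end{abstract}

\maketitle

\section{Foreword: the optimal exponent in Almgren's approximation}

An area minimizing current which is close to a plane of multiplicity $Q$ coincides, outside a small set, with the graph of a Lipschitz $Q$-valued function. This is Almgren's approximation theorem \cite{Alm}. The later steps of his regularity theory need the exceptional set to be smaller than the excess $E$ by a positive power of $E$. De Lellis and Spadaro \cite[Theorem 2.3]{DS3} traced this gain back to an a priori estimate for the density $\bd$ of the excess measure:
\begin{equation}\label{e:DS}
\int_{\{\bd\le1\}\cap B_2}\bd^{\,q}\le C\,E^{q-1}(E+\bA^2)\qquad\text{for some }q>1 .
\end{equation}
Here $\bA$ bounds the curvature of the ambient manifold; all definitions are in Section \ref{s:intro}. Their exponent comes from a Gehring-type argument and is not explicit. We find the exact range.

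\begin{theorem}\label{t:headline}
Let $m,Q\ge2$. For $m$-dimensional area minimizing currents of multiplicity $Q$, the estimate \eqref{e:DS} holds for every $1\le q<\frac{Q}{Q-1}$, and it holds in weak form for $q=\frac Q{Q-1}$. In codimension at least two, \eqref{e:DS} fails for every $q\ge\frac Q{Q-1}$.
\end{theorem}

\subsection{A concentration argument: a short overview}
Put $p=Q/(Q-1)$. For the complex curve $\{w^Q=tz\}$ the density $\bd$ is a multiple of $E|z|^{-2/p}$, so weak $L^p$ is the most one can expect. Suppose that the weak estimate fails along a sequence of currents. We restrict their excess measures to the offending superlevel sets, rescale at a worst ball and normalize. In the limit we obtain a $\Dir$-minimizer $u$ and a nonzero measure $\nu$, which on every ball is controlled by the $p$-th power of the mean energy of $u$.

The measure $\nu$ lives on the singular set of $u$. Branch points of frequency above $1/Q$ are too mild to carry it. We do not know whether points of frequency below $1/Q$ exist. However, they can only occur for $Q\ge3$ and in codimension three, and such a set is too thin to carry $\nu$ because $2p\le3$. After a second blow-up we may therefore assume that $u$ is a cylinder over a $Q$-th root.

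The currents then have to be followed through an unbounded number of scales, with no loss in the exponent. Two things could go wrong: the approximate branch set could gain measure, or the coefficient in front of the root could drift to infinity. The first is excluded by a Reifenberg theorem. For the second we prove that the negative part of a Weiss energy is bounded \emph{linearly} by the drop of the same energy at nearby points.

\subsection{Earlier work, and what is added here}
The estimate \eqref{e:DS} has been extended to other classes of currents, see \cite{DSS,DHMS,Res}, again with an unspecified exponent. Its failure for $m=Q=q=2$ is noted in \cite[Section 6.2]{ICM}. The closest earlier result is due to Spadaro \cite{Sp}: for $\Dir$-minimizers on \emph{planar} domains, $|Du|\in L^s_{\rm loc}$ for all $s<2Q/(Q-1)$, and this range is optimal. His argument uses that the singular points are isolated. We are not aware of an earlier determination of the exponent for $\Dir$-minimizers with $m\ge3$, or for currents in any dimension.

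Deriving integrability from the size of the singular strata is an idea of Cheeger and Naber \cite{CN}; quantitative stratification was applied to $\Dir$-minimizers in \cite{FMS}. Naber and Valtorta \cite{NV} reached weak-type endpoints for harmonic maps by bounding Jones' numbers with the drop of a monotone quantity. Their method was adapted to $\Dir$-minimizers by De Lellis, Marchese, Spadaro and Valtorta \cite{DMSV}, whose rectifiability theorem we use. The flatness estimate \eqref{e:flat} below and the packing argument follow these two papers. The monotone quantity is of the type introduced by Weiss \cite{We}, and the approximation theorems of \cite{DS3} are used throughout.

The Minkowski bounds of \cite{DMSV} concern the points of multiplicity $Q$ of an exact minimizer. The gradient can be large where there are no such points, and for a current the linear theory holds only up to errors. The new ingredients which deal with this are the concentration argument of Section \ref{s:conc} and the lower bound \eqref{e:lower} for the Weiss energy. The example of Section \ref{s:example} also appears to be new.

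\section{Introduction}\label{s:intro}

\subsection{The weak-type estimate}
We work in the setting of \cite{DS3}, with $m,Q\ge2$. Balls in $\R^m$ are denoted by $B_r(x)$, and $\bp$ is the projection of $\R^m\times\R^n$ onto the first factor.

\begin{assumption}\label{a:main}
$\Sigma\subset\R^{m+n}$ is the graph of a $C^2$ map $\Psi:\R^{m+\bar n}\to\R^{n-\bar n}$. Both $\|D\Psi\|_0$ and the supremum $\bA$ of the second fundamental form of $\Sigma$ are at most the dimensional constant $c_0$ of \cite[Assumption 2.1]{DS3}. $T$ is an $m$-dimensional integral current with compact support in $\Sigma$, and $\Omega\subset\R^m$ is an open ball such that
\[
\partial T\res(\Omega\times\R^n)=0,\qquad \bp_\sharp\big(T\res(\Omega\times\R^n)\big)=Q\pt{\Omega}.
\]
Finally, $T$ is area minimizing in $\Sigma\cap(\Omega\times\R^n)$. We then call $T$ \emph{admissible over} $\Omega$.
\end{assumption}

\begin{definition}[Excess]
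For $T$ admissible over $\Omega$ and Borel sets $U\subset\Omega$ put
\[
\be(U):=\|T\|(U\times\R^n)-Q|U|,\qquad \bE(x,r):=\frac{\be(B_r(x))}{|B_r(x)|},\qquad \bd(x):=\limsup_{r\to0}\bE(x,r).
\]
When $\Omega=B_4$ we write $E:=\bE(0,4)$.
\end{definition}

\begin{theorem}[Sharp gradient estimate]\label{t:main}
There is $C=C(m,n,\bar n,Q)$ such that every $T$ admissible over $B_4$ satisfies
\begin{equation}\label{e:main}
\be\big(\{\bd>\lambda\}\cap B_2\big)\le C\,E\left(\frac{E+\bA^2}{\lambda}\right)^{\frac1{Q-1}}\qquad\text{for all }0<\lambda\le1 .
\end{equation}
\end{theorem}

No smallness of $E$ is required, and the left hand side includes the singular part of $\be$.

\begin{corollary}\label{c:Lq}
Let $T$ be admissible over $B_4$ and $p=\frac Q{Q-1}$. For $1\le q<p$ and every Borel set $U\subset B_2$,
\begin{gather}
\int_{\{\bd\le1\}\cap B_2}\bd^{\,q}\le\frac{C}{p-q}\,E\,(E+\bA^2)^{q-1},\label{e:Lq}\\
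\be(U)\le C\,(E+\bA^2)\Big(|U|^{\frac1Q}+(E+\bA^2)^{\frac1{Q-1}}\Big).\label{e:strong}
\end{gather}
\end{corollary}

Since $q<2$, \eqref{e:Lq} implies \eqref{e:DS}. The bound \eqref{e:strong} is the sharp form of Almgren's strong excess estimate \cite[Theorem 7.1]{DS3}.

\begin{remark}[Optimality]\label{r:sharp}
Let $\bar n\ge2$, let $\Sigma$ be flat and let $T$ be a large bounded portion of the calibrated surface $\{(z,y,w)\in\C\times\R^{m-2}\times\C: w^Q=tz\}$, with $t>0$ small. Then $\bd=Q^{-1}t^{2/Q}|z|^{2/Q-2}=cE|z|^{-2/p}$. Hence the two sides of \eqref{e:main} are comparable for all $\lambda\in[E,1]$. Moreover $\int_{\{\bd\le1\}\cap B_2}\bd^{\,q}$ is comparable to $E^p|\log E|$ if $q=p$ and to $E^p$ if $q>p$. Together with Theorem \ref{t:main} and Corollary \ref{c:Lq}, this proves Theorem \ref{t:headline}.
\end{remark}

The proof of Theorem \ref{t:main} combines:
\begin{itemize}
\item[(a)] a single Lipschitz approximation which is almost stationary at every scale where the excess is small (Proposition \ref{p:all});
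\item[(b)] a compactness argument which reduces the problem to cylinders over a $Q$-th root (Proposition \ref{p:reduction});
\item[(c)] flatness and a one-sided bound for the Weiss energy near such cylinders (Proposition \ref{p:key}).
\end{itemize}

\subsection{Optimal Lipschitz approximation}
We denote by $\bG_f$ the current associated with the graph of a Lipschitz $Q$-valued map $f$. We say that $T=\bG_f$ \emph{over} $K$ if the two currents have the same restriction to $K\times\R^n$.

\begin{theorem}[Optimal strong approximation]\label{t:approx}
Let $T$ be admissible over $B_4$ and $16^mE<\lambda<1$. There are a map $f:B_1\to\Iq(\R^n)$ with graph in $\Sigma$ and a Borel set $K\subset B_1$ such that $T=\bG_f$ over $K$ and
\[
\Lip(f)\le C\big(\lambda^{1/2}+\|D\Psi\|_0\big),\qquad |B_1\setminus K|\le C\,\frac E\lambda\left(\frac{E+\bA^2}{\lambda}\right)^{\frac1{Q-1}} .
\]
If $\Sigma=\R^{m+n}$, $E$ is small and $\gamma_1=\frac1{3Q-1}$, one can achieve
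\begin{equation}\label{e:gamma1}
\Lip(f)\le CE^{\gamma_1},\qquad |B_1\setminus K|+\sup_{\sigma\le1}\Big|\be(B_\sigma)-\frac12\int_{B_\sigma}|Df|^2\Big|\le CE^{1+\gamma_1}.
\end{equation}
For $n\ge2$ this is false with any larger $\gamma_1$.
\end{theorem}

\subsection{Dir-minimizing functions}
The linear counterpart of Theorem \ref{t:main} needs no upper bound on the level.

\begin{theorem}[Sharp integrability of $\Dir$-minimizers]\label{t:linear}
If $u:B_4\to\Iq(\R^n)$ is $\Dir$-minimizing, then
\[
\big|\{|Du|>s\}\cap B_2\big|\le C(m,n,Q)\left(\frac{\|Du\|_{L^2(B_4)}}{s}\right)^{\frac{2Q}{Q-1}}\qquad\text{for all }s>0 .
\]
\end{theorem}

The exponent is attained by $u(z,y)=\sum_{w^Q=z}\pt w$, cf.~\cite{Sp}.

\subsection{The truncation is necessary}
In \cite[Section 10]{Sur} De Lellis asks whether $\be$ is absolutely continuous and satisfies a higher integrability estimate without the restriction to $\{\bd\le1\}$. In the generality of Assumption \ref{a:main} both assertions fail.

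\begin{theorem}[A vertical disk]\label{t:example}
Let $Q\ge3$, $m=\bar n=2$, $n=4$ and $\eps>0$. There are a smooth $\Sigma$ and a current $T$ admissible over $B_4$, with $E+\bA+\|D\Psi\|_0<\eps$, such that $\be(\{0\})>0$ and $\bd\notin L^q(B_2)$ for any $q>1$.
\end{theorem}

In particular \eqref{e:main} cannot hold for all $\lambda>0$. We do not settle whether the truncation can be removed when $\Sigma$ is flat, or when $Q=2$.

\subsection{Notation}
Throughout the paper
\begin{equation}\label{e:exponents}
\alpha:=\frac1Q,\qquad p:=\frac Q{Q-1},\qquad\text{so that}\qquad p\,(2-2\alpha)=2 .
\end{equation}
For $Q$-valued maps we follow \cite{DS1}. The metric on $\Iq$ is $\cG$ and the average of the values of $u$ is $\etaa\circ u$. We write $u\oplus y=\sum_i\pt{u_i+y}$ and $\mathring u=u\oplus(-\etaa\circ u)$. Expressions such as $u\cdot\partial_au$ or $|X\cdot Du-\alpha u|^2$ include a sum over the $Q$ values. By $\xii$ we denote a biLipschitz embedding of $\Iq$ into a Euclidean space with $|D(\xii\circ u)|=|Du|$. The numbering of \cite{DS3} is that of the version whose first section is the Foreword.

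A dilation of $\R^{m+n}$ by $1/r$ leaves $\bE$ and $\bd$ unchanged at corresponding balls and points, and replaces $\bA$ by $r\bA$. Results stated on $B_4$ will be used on other balls in this way.

\section{Lipschitz approximation at all scales}\label{s:lip}

We first record what we need from \cite{DS3}. Let $\mathbf m\be(x)$ be the supremum of $\be(B)/|B|$ over the balls $B$ with $x\in B\subset B_4$.

\begin{theorem}[De Lellis--Spadaro]\label{t:DS}
There are $\eps_0,\gamma_0,C>0$ such that the following holds for $T$ admissible over $B_4$.
\begin{itemize}
\item[(a)] \cite[Proposition 3.2]{DS3} If $16^mE<\delta<1$, there is $f:B_3\to\Iq(\R^n)$ with graph in $\Sigma$ such that $\Lip(f)\le C(\delta^{1/2}+\|D\Psi\|_0)$ and $T=\bG_f$ over $K=\{\mathbf m\be<\delta\}\cap B_3$.
\item[(b)] \cite[Theorem 7.1]{DS3} If $E<\eps_0$, then $\be(U)\le C(E^{\gamma_0}+|U|^{\gamma_0})(E+\bA^2)$ for every Borel set $U\subset B_{9/8}$.
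\item[(c)] \cite[Theorem 2.4]{DS3} If $E<\eps_0$, there are $f:B_1\to\Iq(\R^n)$ and $K\subset B_1$ such that $T=\bG_f$ over $K$, $\Lip(f)\le C(E^{\gamma_0}+\bA)$ and
\[
|B_1\setminus K|+\Big|\be(B_1)-\frac12\int_{B_1}|Df|^2\Big|\le CE^{\gamma_0}(E+\bA^2).
\]
\item[(d)] \cite[Remark 2.5, Theorem 2.6]{DS3} Suppose in addition that $\bA^2\le E$. After an isometry of $\R^n$ we have $\|D\Psi\|_0\le CE^{1/2}$ and $\|D^2\Psi\|_0\le C\bA$, and there is a $\Dir$-minimizer $v:B_1\to\Iq(\R^{\bar n})$ such that $w=\sum_i\pt{(v_i,\Psi(\cdot,v_i))}$ and the map $f$ of (c) satisfy
\[
\int_{B_1}\cG(f,w)^2+(|Df|-|Dw|)^2=o(E)\qquad\text{uniformly as }E\to0 .
\]
\end{itemize}
\end{theorem}

By differentiation of measures, for $\tau>0$ and Borel sets $U$,
\begin{equation}\label{e:density}
\be(U\cap\{\bd\le\tau\})\le\tau|U|,\qquad \tau\,|U\cap\{\bd>\tau\}|\le\be(U\cap\{\bd>\tau\}).
\end{equation}
The first inequality and Vitali's covering lemma show that, if $U$ is covered by balls $B\subset U'$ with $\be(B)\ge2\tau|B|$, then
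\begin{equation}\label{e:cover}
|U|\le C\tau^{-1}\be(U'\cap\{\bd>\tau\}).
\end{equation}

The point of the next statement is that $f$ does not depend on the ball $B_r(x)$.

\begin{proposition}[One approximation for all scales]\label{p:all}
There are $t_0,\gamma,C>0$ with the following property. Let $T$ be admissible over $B_4$, and let $x\in B_1$, $r\le\frac18$ and $0<t\le t_0$ satisfy
\begin{equation}\label{e:ancestors}
E\le t,\qquad r^2\bA^2\le t,\qquad \bE(x,s)\le t\quad\text{for }8r\le s\le1 .
\end{equation}
Then $f$ and $K$, given by Theorem \ref{t:DS}(a) with $\delta=\frac12$, satisfy
\begin{equation}\label{e:TV}
|B_r(x)\setminus K|+\big|\be-\tfrac12|Df|^2\cL^m\big|(B_r(x))\le Ct^{1+\gamma}r^m .
\end{equation}
Put $w(X)=t^{-1/2}r^{-1}\mathring f(x+rX)$ and suppose $\int_{B_1}|w|^2\le1$. If $\varphi:\R^m\to\R$ and $Y:\R^m\to\R^m$ vanish outside $B_1$ and have $C^2$ norm at most $1$, then
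\begin{align}
\Big|\int\varphi|Dw|^2+\sum_a w\cdot\partial_aw\,\partial_a\varphi\Big|&\le C\big(t^\gamma+r\bA t^{-1/2}\big),\label{e:outer}\\
\Big|\int|Dw|^2\dv Y-2\sum_{a,b}\partial_aw\cdot\partial_bw\,\partial_aY^b\Big|&\le C\big(t^\gamma+r\bA t^{-1/2}\big).\label{e:inner}
\end{align}
\end{proposition}

\begin{proof}
\emph{Step 1. The error set.} Let $U=\{\bd>t^{1/2}\}\cap B_{2r}(x)$. By \eqref{e:density}, $|U|\le Ct^{1/2}r^m$. Theorem \ref{t:DS}(b), applied over $B_{8r}(x)$, gives $\be(U)\le Ct^{1+\gamma}r^m$ for some $\gamma\in(0,\frac14]$.

Each point of $B_r(x)\setminus K$ lies in a ball $B$ with $\be(B)\ge|B|/4$. If the radius of $B$ were at least $r/2$, then \eqref{e:ancestors} would give $\be(B)\le64^mt|B|$, which is impossible for $t_0$ small. Hence $B\subset B_{2r}(x)$, and \eqref{e:cover} yields $|B_r(x)\setminus K|\le C\be(U)$. Also $\be(B_r(x)\setminus K)\le\be(U)+|B_r(x)\setminus K|$. Almost everywhere on $K$ we have $|Df|^2\le C\bd\le C$, so that $\int_{K\cap B_r(x)}|Df|^3\le Ct^{1/4}\be(B_r(x))+C\be(U)$. Since $\Lip(f)\le C$, we conclude that
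\begin{equation}\label{e:errors}
|B_r(x)\setminus K|+\|T\|\big((B_r(x)\setminus K)\times\R^n\big)+\int_{B_r(x)}|Df|^3\le Ct^{1+\gamma}r^m .
\end{equation}
The Taylor expansion of the area element now gives \eqref{e:TV}.

\medskip
\emph{Step 2. The first variation.} Rescale so that $x=0$ and $r=1$; note that $\int_{B_1}|Df|^2\le Ct$. In $\R^{m+n}$ the current $T$ has a generalized mean curvature $\vec H$, which is normal to $\Sigma$ and bounded by $m\bA$. Being normal to $T$, it satisfies $|\bp(\vec H)|\le C\bA|\vec T-\vec\pi_0|$, where $\vec\pi_0$ orients $\R^m$. Recall that $\int_{B_1\times\R^n}|\vec T-\vec\pi_0|^2d\|T\|=2\be(B_1)$. The metric $g$ on a sheet of the graph of $f$ satisfies
\[
\sqrt{\det g}\;g^{ab}=\big(1+\tfrac12|Df_i|^2\big)\delta_{ab}-\partial_af_i\cdot\partial_bf_i+O(|Df_i|^4).
\]
We test the first variation of $T$ with the fields $(Y(x),0)$ and $(0,\psi(x,y))$, where $\psi$ is $C^1$ and vanishes for $x\notin B_1$. Replacing $T$ by $\bG_f$ by means of \eqref{e:errors}, we get
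\begin{gather}
\Big|\int|Df|^2\dv Y-2\sum_{a,b}\partial_af\cdot\partial_bf\,\partial_aY^b\Big|\le C\big(t^{1+\gamma}+\bA t^{1/2}\big),\label{e:innerf}\\
\Big|\int\sum_iDf_i:D\big(\psi(x,f_i)\big)\Big|\le C\|\psi\|_{C^1}t^{1+\gamma}+C\bA\int\sum_i|\psi(x,f_i)| .\label{e:outerf}
\end{gather}

\emph{Step 3. Removing the average.} Let $h=\etaa\circ f$. The map $\mathring f$ is Lipschitz and bounded in $L^2(B_1)$, so $|\mathring f|\le C$ on $B_1$. Choose $\Theta\in C^1_c(\R^n,\R^n)$ equal to the identity on a ball of larger radius. Use \eqref{e:outerf} with $\psi=\varphi(x)\Theta(y-h_j(x))$, where $h_j$ are mollifications of $h$, and let $j\to\infty$. Since $\sum_i\mathring f_i=0$, we obtain \eqref{e:outer}.

By approximation, \eqref{e:outerf} also applies to $\psi=b(x)$ with $b$ Lipschitz and vanishing outside $B_1$. For small $|\tau|$ take $b=h\circ(\mathrm{id}+\tau Y)-h$. Then $\Lip(b)\le C$ and $\int|b|\le C|\tau|t^{1/2}$, whence
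\[
\int_{B_1}|D(h+b)|^2-|Dh|^2\ge2\int Dh:Db\ge-Ct^{1+\gamma}-C\bA|\tau|t^{1/2}.
\]
By a change of variables, the left hand side equals
\[
-\tau\int\Big(|Dh|^2\dv Y-2\sum_{a,b}\partial_ah\cdot\partial_bh\,\partial_aY^b\Big)+O(\tau^2t).
\]
The choice $\tau=\pm t^{\gamma/2}$ proves \eqref{e:innerf} for $h$ in place of $f$, with $\gamma/2$ in place of $\gamma$. Finally $\partial_af\cdot\partial_bf=\partial_a\mathring f\cdot\partial_b\mathring f+Q\,\partial_ah\cdot\partial_bh$, and \eqref{e:inner} follows after halving $\gamma$.
\end{proof}

\section{Blow-up sequences}\label{s:blowup}

In this section we describe the limits of currents with vanishing excess, and we show that the density stays bounded where the sheets of the limit are separated.

\begin{definition}[Blow-up sequence]\label{d:blowup}
Let $\Omega$ be $B_4$ or $\R^m$. A \emph{blow-up sequence} on $\Omega$ consists of numbers $\eps_k>0$ and currents $T_k$ admissible over balls $\Omega_k$ such that:
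\begin{itemize}
\item every compact subset of $\Omega$ lies in $\Omega_k$ for large $k$;
\item $\eps_k\to0$ and $\bA_k^2/\eps_k\to0$;
\item the measures $\be_k/\eps_k$ are bounded on compact subsets of $\Omega$.
\end{itemize}
\end{definition}

Let $g_k(x)\in\Iq(\R^n)$ be the slice of $T_k$ over $x$, whenever this slice is a sum of $Q$ positive Dirac masses. Each map $f$ of Theorem \ref{t:DS} equals $g_k$ almost everywhere on its set $K$. When we speak of convergence in measure, the points where $g_k$ is undefined count as exceptional.

\begin{lemma}[Compactness]\label{l:compact}
Consider a blow-up sequence and a ball $B=B_R(x_0)$ with $\bar B_{4R}(x_0)\subset\Omega$. Along a subsequence there are locally $\Dir$-minimizing maps $u^j:B\to\mathcal A_{Q_j}(\R^n)$, $1\le j\le J$, with $\sum_jQ_j=Q$, and vectors $y_k^j$ with $|y^i_k-y^j_k|\to\infty$ for $i\ne j$, such that, locally in $B$:
\begin{itemize}
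\item[(i)] $\be_k/\eps_k\to\frac12|Du|^2\cL^m$ in total variation, where $|Du|^2:=\sum_j|Du^j|^2$;
\item[(ii)] $\cG\big(\eps_k^{-1/2}g_k,\sum_ju^j\oplus y^j_k\big)\to0$ in measure.
\end{itemize}
\end{lemma}

If $J=1$ we say that the sequence \emph{converges to} $u=u^1$ in $B$. By (ii), this limit is determined up to a translation of $\R^n$.

\begin{proof}
Rescale so that $B=B_1$, and let $f_k,K_k$ be given by Theorem \ref{t:DS}(c). If $E_k<\bA_k^2$ along a subsequence, then $\be_k(B_1)+\int|Df_k|^2=o(\eps_k)$. In this case the Poincar\'e inequality gives the claim with constant maps $u^j$.

Otherwise let $v_k,w_k$ be as in Theorem \ref{t:DS}(d). By (c) and the Taylor expansion of the area on $K_k$, we have $|\be_k-\frac12|Df_k|^2\cL^m|(B_1)=o(\eps_k)$. It thus suffices to prove (i) and (ii) for $\frac12|Dw_k|^2\cL^m$ and $w_k$.

The minimizers $\eps_k^{-1/2}v_k$ have bounded energy, so they are locally equi-H\"older \cite[Theorem 3.9]{DS1}. Along a subsequence their values at the origin form $J$ clusters, of bounded diameter and at diverging mutual distances. On compact subsets of $B_1$ the maps split accordingly. After a translation, each summand converges locally uniformly to a local minimizer $v^j$, with local convergence of the energies \cite[Proposition 3.20]{DS1}. Composing with $\xii$ shows that the norms of the gradients converge in $L^2_{\rm loc}$.

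Since $\|D\Psi_k\|_0\le C\eps_k^{1/2}$ and $\|D^2\Psi_k\|_0=o(\eps_k^{1/2})$, the gradients of the functions $\eps_k^{-1/2}\Psi_k(\cdot,v_{k,i})$ in the $j$-th cluster converge in $L^2_{\rm loc}$, along a subsequence, to one constant matrix $\ell^j$. The map $u^j=\sum_i\pt{(v^j_i,\ell^jx)}$ is locally minimizing, because both of its components are. Passing to the limit in the isometries of (d) completes the proof.
\end{proof}

\begin{lemma}[Separated sheets]\label{l:separated}
Suppose that a blow-up sequence converges to $u$ near $x_0$ and that $u(x_0)$ consists of $Q$ distinct points. Then there are a constant $C$ and a neighborhood of $x_0$ on which $\bd_k\le C\eps_k$ for all large $k$.
\end{lemma}

\begin{proof}
\emph{Step 1. Morrey decay.} $\Dir$-minimizers satisfy $\fint_{B_s}|Du|^2\le Cs^{2\beta_0-2}\fint_{B_1}|Du|^2$ for $s\le1$, with a dimensional $\beta_0\in(0,1)$ \cite[Section 3.3]{DS1}. Fix $\beta\in(0,\beta_0)$. Lemma \ref{l:compact} and an argument by contradiction give dimensional constants $\vartheta,\eps_1\in(0,1)$ such that, for $T$ admissible over $B_r(x)$,
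\begin{equation}\label{e:morrey}
\bE(x,r)\le t\le\eps_1\ \text{ and }\ r^2\bA^2\le\eps_1t\quad\Longrightarrow\quad\bE(x,\vartheta r)\le\vartheta^{2\beta-2}t .
\end{equation}
We are free to decrease $\eps_1$ below.

\medskip
\emph{Step 2. A height bound.} Near $x_0$ the map $u$ is a sum of $Q$ harmonic functions. Fix a small $r$. For large $k$ and all $x\in B_r(x_0)$ we have $\bE_k(x,r)\le C_1\eps_k$. Here and in this step, the constants do not depend on $r$ or $k$. Put $r_j=\vartheta^jr$ and $t_j=\vartheta^{j(2\beta-2)}C_1\eps_k$, and let $l$ be the last index with $t_l\le\eps_1$. By \eqref{e:morrey}, $\bE_k(x,r_j)\le t_j$ for $j\le l$.

Let $f_j$ be the approximation of Theorem \ref{t:DS}(c) on $B_{r_j/4}(x)$. The Poincar\'e inequality gives $S_j\in\Iq$ with $\fint\cG(f_j,S_j)^2\le Cr_j^2t_j$. If $\eps_1$ is small, $f_j=f_{j+1}$ on half of $B_{r_{j+1}/4}(x)$. Therefore
\[
\cG(S_j,S_{j+1})\le Cr_jt_j^{1/2}\le C\vartheta^{j\beta}r\eps_k^{1/2}.
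\]
Now let $(x,y)\in\spt T_k$. By the monotonicity formula, $T_k$ has mass at least $cr_l^m$ in the ball of $\R^{m+n}$ with center $(x,y)$ and radius $r_l/4$. At most $C\eps_1r_l^m$ of this mass lies off the graph of $f_l$. So the graph meets the ball, and $\dist(y,\spt S_l)\le Cr_l\le Cr_lt_l^{1/2}$, because $t_l>\vartheta^2\eps_1$. Summing over $j$ gives $\dist(y,\spt S_0)\le Cr\eps_k^{1/2}$. By Lemma \ref{l:compact}(ii), $\cG(\eps_k^{-1/2}S_0,u(x_0)\oplus y_k)\le Cr$ for large $k$, uniformly in $x$.

Thus, over $B_r(x_0)$, the support of $T_k$ lies within $Cr\eps_k^{1/2}$ of $Q$ horizontal planes whose mutual distances are at least $c\eps_k^{1/2}$.

\medskip
\emph{Step 3. Conclusion.} Fix $r$ so small that these $Q$ neighborhoods are disjoint. Over $B_r(x_0)$, the current $T_k$ splits into $Q$ currents without boundary, each stationary in $\Sigma_k$. By the constancy theorem and Lemma \ref{l:compact}(ii), each of them projects with multiplicity one. Hence each has excess at most $C\eps_k$. By Allard's theorem \cite{All}, \cite[Chapter 5]{Sim}, over a smaller fixed ball they are graphs of functions with gradient at most $C(\eps_k^{1/2}+\bA_k)$.
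\end{proof}

\begin{remark}[The linear case]\label{r:linear}
From now on we use only Proposition \ref{p:all} and Lemmas \ref{l:compact} and \ref{l:separated} about the currents, and the maps $f$ enter only as $W^{1,2}$ maps. The three statements remain true if $T$ is replaced by a $\Dir$-minimizer $v$, with $\be=\frac12|Dv|^2\cL^m$, $\bA=0$, $f=g=v$ and $K$ the whole ball. Indeed, the left hand sides in Proposition \ref{p:all} then vanish, because $\mathring v$ is minimizing \cite[Proposition 3.1, Lemma 3.23]{DS1}. Lemma \ref{l:compact} holds with locally uniform convergence, by the second paragraph of its proof. Lemma \ref{l:separated} then follows from the interior estimates for harmonic functions. So the proof of Theorem \ref{t:main} applies verbatim to $\Dir$-minimizers.
\end{remark}

\section{Branch points of lowest frequency}\label{s:dir}

Let $v$ be a $Q'$-valued $\Dir$-minimizer on a connected domain, with $\etaa\circ v=0$ and positive energy. Its \emph{zeros} are the points where $v=Q'\pt0$, and its frequency function is $I(x,r)=r\int_{B_r(x)}|Dv|^2/\int_{\partial B_r(x)}|v|^2$. We use the following facts.

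\begin{itemize}
\item[(F1)] \cite[Sections 3.3--3.5]{DS1} $I(x,r)$ is nondecreasing in $r$, and it is constant only if $v$ is homogeneous about $x$. Moreover $r\partial_r\log\fint_{\partial B_r(x)}|v|^2=2I(x,r)$. At a zero $x$, the frequency $I(x):=I(x,0^+)$ is at least a dimensional $\beta_0>0$, and $\fint_{B_r(x)}|Dv|^2=O(r^{2I(x)-2})$. The tangent maps at $x$ are nontrivial minimizers, homogeneous of degree $I(x)$.
\item[(F2)] \cite[Lemma 3.24, Proposition 5.1]{DS1} If $v$ is homogeneous and invariant along an $(m-2)$-plane, its degree is at least $1/Q'$. In case of equality $v(z,y)=\sum_{\zeta^{Q'}=z}\pt{L\zeta}$ in suitable orthonormal coordinates $(z,y)\in\C\times\R^{m-2}$, where $L:\C\to\R^n$ is real linear and injective.
\item[(F3)] \cite[Theorem 1.3]{DMSV} Every $\Dir$-minimizer is locally a sum of harmonic functions outside a closed, countably $(m-2)$-rectifiable set, its singular set. In particular this set is $\sigma$-finite for $\cH^{m-2}$.
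\end{itemize}

\begin{definition}[Models]
A \emph{model} is a locally $\Dir$-minimizing map on $\R^m$ which, after a rigid motion of $\R^m$, has the form $\sum_{\zeta^Q=z}\pt{L\zeta}$ with $L$ injective. The affine plane $\{z=0\}$ is its \emph{spine}.
\end{definition}

Off the spine, a model takes $Q$ distinct values. A translation leaves it invariant only if it is parallel to the spine.

If $u$ is a minimizer and $u(x)=\sum_iQ_i\pt{P_i}$ with distinct points $P_i$, then near $x$ the map $u$ is a sum of minimizers $v^i$ with $v^i(x)=Q_i\pt{P_i}$. We call them the \emph{components} of $u$ at $x$. The frequency of a component is that of $\mathring v^i$ at $x$, and it is $+\infty$ if $\mathring v^i$ is trivial. The averages $\etaa\circ v^i$ are harmonic. So, if $\iota(x)$ is the minimum of $1$ and of the frequencies of the components, (F1) gives
\begin{equation}\label{e:iota}
\fint_{B_r(x)}|Du|^2=O\big(r^{2\iota(x)-2}\big)\quad\text{as }r\to0,\qquad \iota(x)\ge\beta_0 .
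\end{equation}

\begin{lemma}[Low frequency is rare]\label{l:low}
Let $u$ be a minimizer with at most $Q$ values. Let $N(u)$ be the set of points at which some component, with $Q'$ values, has frequency less than $1/Q'$. Then $N(u)$ has Hausdorff dimension at most $m-3$. It is empty if $m=2$ or $Q=2$.
\end{lemma}

\begin{proof}
This is Federer's dimension reduction, as in \cite[Section 3.6]{DS1}. By a countable covering it suffices to consider the zeros with $I(x)<1/Q'$ of a map $v$ as above. If there is one, a tangent map $w$ is homogeneous of some degree $b\in(0,1/Q')$. Let $V$ be the largest subspace along which $w$ is invariant. By (F2), $\dim V\le m-3$, which settles the case $m=2$.

Suppose that $w$ has a zero $x\notin V$. The frequency function of $w$ at $x$ tends to $b$ at infinity. So every tangent map at $x$ has degree at most $b$, and it is invariant along $V+\R x$. We may replace $w$ by it. By (F2), this can be repeated only finitely many times, and we end with a map $w$ whose zero set is exactly $V$, where $\dim V\le m-3$.

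If $Q'=2$, then $w=\pt h+\pt{-h}$ on the simply connected set $\R^m\setminus V$, with $h$ harmonic. The restriction of $h$ to the unit sphere of $V^\perp$ is an eigenfunction, so the degree of $w$ is an integer. This is a contradiction.

In general, suppose that the zeros under consideration have positive $\cH^s$ measure for some $s>m-3$. At each step choose a point where the zero set has positive upper $\cH^s_\infty$ density, and blow up along radii realizing it. This is possible outside $V$, because $\cH^s(V)=0$. By upper semicontinuity of $\cH^s_\infty$ on compact sets, the zero set of each map has positive $\cH^s$ measure. For the last map this is false.
\end{proof}

\begin{lemma}[Rigidity]\label{l:rigid}
Let $u$ be a $Q$-valued local minimizer on $\R^m$ with $\fint_{B_R}|Du|^2\le CR^{2\alpha-2}$ for $R\ge1$. Then $\etaa\circ u$ is constant. The zeros of $\mathring u$ with frequency $\alpha$, if there are any, form an affine subspace along which $\mathring u$ is invariant, and $\mathring u$ is $\alpha$-homogeneous about each of them.
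\end{lemma}

\begin{proof}
The first claim is Liouville's theorem. Let $x$ be a zero with frequency $\alpha$. If $I(x,r)>\alpha$ for some $r$, then by (F1) the energy grows faster than allowed. So $\mathring u$ is $\alpha$-homogeneous about $x$. Subtracting Euler's identities at two such points $x,x'$ gives $(x-x')\cdot D\mathring u=0$.
\end{proof}

\section{Concentration}\label{s:conc}

A failure of Theorem \ref{t:main} will produce the following object.

\begin{definition}[Concentrating sequence]\label{d:conc}
A blow-up sequence on $\Omega$ is \emph{concentrating} if there are $\lambda_k\in(0,1]$, positive numbers $\sigma_k\to0$ and a constant $\Lambda$ with the following property. The measures
\[
\nu_k:=\sigma_k\,\lambda_k^{p-1}\eps_k^{-p}\;\be_k\res Z_k,\qquad\text{where } Z_k:=\{\bd_k>\lambda_k\},
\]
converge weakly$^*$ in $\Omega$ to a measure $\nu\neq0$, and
\begin{equation}\label{e:dom}
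\nu_k(B_r(x))\le\Lambda\,r^m\big(1+\bE_k(x,4r)/\eps_k\big)^p\qquad\text{whenever }B_{4r}(x)\subset\Omega_k .
\end{equation}
\end{definition}

\begin{theorem}\label{t:none}
There is no concentrating sequence.
\end{theorem}

Since $\nu_k\le\sigma_k(\lambda_k/\eps_k)^{p-1}\be_k/\eps_k$, the condition $\nu\ne0$ forces
\begin{equation}\label{e:gap}
\lambda_k/\eps_k\to\infty .
\end{equation}
In particular, the requirement $\eps_k\to0$ follows from the other ones.

The \emph{rescaled sequence at} $(x_k,r_k)$, for bounded $r_k$, is obtained by moving $x_k$ to the origin, dilating by $1/r_k$, keeping $\lambda_k$ and $\sigma_k$, and setting $\eps_k'=\eps_kr_k^{2\alpha-2}$. By \eqref{e:exponents},
\begin{equation}\label{e:rescaled}
\nu_k'(U)=r_k^{2-m}\nu_k(x_k+r_kU).
\end{equation}
As $\eps_k'\ge c\eps_k$, the bound \eqref{e:dom} is preserved, possibly with a larger $\Lambda$, and so is the smallness of the curvature. The rescaled sequence is therefore concentrating, provided that $\be'_k/\eps_k'$ is locally bounded and $\nu_k'$ has a nonzero limit.

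In this section we reduce Theorem \ref{t:none} to a special case.

\begin{proposition}[Reduction to a model]\label{p:reduction}
If there is a concentrating sequence, then there is one on $\R^m$ which converges to a model and has $0\in\spt\nu$.
\end{proposition}

\subsection{Where the limit measure lives}

\begin{lemma}\label{l:where}
Consider a concentrating sequence, and let $B$ and $u^j$ be as in Lemma \ref{l:compact}. If $\nu(B)>0$, then $J=1$. Moreover $\nu$-almost every $x\in B$ is a zero of $\mathring u$ with frequency $\alpha$, and satisfies
\begin{equation}\label{e:updens}
\limsup_{r\to0}r^{2-m}\nu(B_r(x))>0 .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1. Regular points.} Let $x_0$ be a regular point of every $u^j$. Choose $\rho$ and $M\ge1$ such that $|Du|^2\le M$ on $\bar B_{2\rho}(x_0)\subset B$. Put $\mu_k=|\be_k/\eps_k-\frac12|Du|^2\cL^m|$, so that $\mu_k(B_{2\rho}(x_0))\to0$.

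Let $k$ be large and $x\in Z_k\cap B_\rho(x_0)$. Then $\bE_k(x,s)<M\eps_k$ for $s\in[\rho/20,\rho]$, while $\bd_k(x)>M\eps_k$ by \eqref{e:gap}. Hence there is $r_x\le\rho/20$ with
\[
\bE_k(x,r_x)\ge M\eps_k>\bE_k(x,20r_x).
\]
The first inequality gives $\mu_k(B_{r_x}(x))\ge\frac12|B_{r_x}(x)|$. The second one and \eqref{e:dom} give $\nu_k(B_{5r_x}(x))\le Cr_x^m$. By Vitali's lemma, $\nu_k(B_\rho(x_0))\le C\mu_k(B_{2\rho}(x_0))\to0$. Thus $\nu\res B$ is concentrated on the union of the singular sets of the maps $u^j$.

\medskip
\emph{Step 2. Singular points.} By (F3) and the density theorem \cite[Theorem 3.2]{Sim}, \eqref{e:updens} holds for $\nu$-almost every $x\in B$. Let $\iota(x)$ be the smallest of the exponents in \eqref{e:iota} for the maps $u^j$. Passing to the limit in \eqref{e:dom}, we find
\begin{equation}\label{e:nuiota}
\nu(B_r(x))=O\big(r^{m-2p(1-\iota(x))}\big).
\end{equation}
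By \eqref{e:exponents} and \eqref{e:updens}, $\iota(x)\le\alpha$ for $\nu$-almost every $x$.

We claim that $N=\bigcup_jN(u^j)$ is $\nu$-negligible. If $m=2$ or $Q=2$, it is empty by Lemma \ref{l:low}. Otherwise $2p\le3$, and \eqref{e:nuiota} gives $\nu(B_r(x))=O(r^s)$ at every point, with $s=m-3+3\beta_0$. Since $\cH^s(N)=0$, the claim follows from the density theorem.

So, at $\nu$-almost every point, some component with $Q'\le Q$ values has frequency at most $1/Q$ and at least $1/Q'$. This forces $Q'=Q$, and proves the lemma.
\end{proof}

\begin{lemma}[Critical growth]\label{l:growth}
Suppose that a concentrating sequence on $\R^m$ satisfies
\begin{equation}\label{e:growth}
\limsup_k\bE_k(0,R)/\eps_k\le CR^{2\alpha-2}\qquad\text{for all }R\ge1 .
\end{equation}
Then a subsequence converges to a model on every ball. If $V$ is its spine, then:
\begin{itemize}
\item[(i)] $\spt\nu\subset V$, and $\nu(B_r(x))\le Cr^{m-2}$ for $x\in V$ and $r\le1$;
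\item[(ii)] every limit point of a sequence $x_k\in Z_k$ belongs to $V$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply Lemma \ref{l:compact} on larger and larger balls and take a diagonal subsequence. By Lemma \ref{l:where}, $J=1$ on each ball charged by $\nu$. The limits agree up to translations of $\R^n$, so they define a local minimizer $u$ on $\R^m$. It satisfies the hypothesis of Lemma \ref{l:rigid}, and we may assume $\etaa\circ u=0$.

By Lemma \ref{l:where}, $\nu$ is concentrated on the affine subspace $V$ of Lemma \ref{l:rigid}. Homogeneity and \eqref{e:dom} give the bound in (i). Since $\nu\ne0$, this bound implies $\dim V\ge m-2$. By (F2), $u$ is a model with spine $V$. Finally, (ii) follows from Lemma \ref{l:separated} and \eqref{e:gap}.
\end{proof}

\subsection{Proof of Proposition \ref{p:reduction}}
Apply Lemmas \ref{l:compact} and \ref{l:where} in a small ball centered at a point of $\spt\nu$. We find a point $x_0$, radii $r_j\to0$ and constants $c,C,s_0>0$ such that
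\[
\nu(B_{r_j}(x_0))\ge2cr_j^{m-2},\qquad\fint_{B_s(x_0)}|Du|^2\le Cs^{2\alpha-2}\quad\text{for }s\le s_0 .
\]
Choose $k_j\uparrow\infty$ so fast that $\nu_{k_j}(B_{r_j}(x_0))\ge cr_j^{m-2}$ and $\bE_{k_j}(x_0,s)\le C\eps_{k_j}s^{2\alpha-2}$ for all $s\in[r_j,s_0]$. By \eqref{e:rescaled}, a subsequence of the rescaled sequence at $(x_0,r_j)$ is concentrating on $\R^m$ and satisfies \eqref{e:growth}. It remains to apply Lemma \ref{l:growth} and to move a point of the support of the limit measure to the origin.\qed

\section{No concentration at a model}\label{s:model}

We now prove Theorem \ref{t:none}. Suppose that a sequence as in Proposition \ref{p:reduction} exists, and let $u$ be its limit. Define
\[
t_k(r):=\eps_kr^{2\alpha-2},\qquad a_k(x,r):=\frac{\bE_k(x,r)}{t_k(r)},\qquad a_\infty:=\frac12\fint_{B_1}|Du|^2>0 .
\]
Put $X_k=Z_k\cap B_{1/2}$ and $c_*=\frac12\nu(B_{1/2})>0$, so that $\nu_k(X_k)\ge c_*$ for large $k$. The sets $X_k$ approach the spine of $u$ by Lemma \ref{l:separated}. Hence there are $R_k\to\infty$ such that
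\begin{equation}\label{e:top}
\sup\big\{|a_k(x,s)-a_\infty|:\ x\in X_k,\ 1\le s\le R_k\big\}\to0 .
\end{equation}

Fix $\kappa\in(0,2^{2-m}c_*]$; it will be chosen at the end. In this section $k$ is always large. The constants $C$ and $c$ may depend on $\kappa$ and on the sequence, but not on $k$.

\subsection{Good pairs}
A pair $(x,r)$ with $x\in X_k$ and $0<r\le2$ is \emph{good} if
\begin{equation}\label{e:good}
\nu_k(\bar B_s(x))\ge\kappa s^{m-2}\quad\text{and}\quad a_k(x,s)\le2a_\infty\qquad\text{for all }s\in[r,2].
\end{equation}
Every pair $(x,1)$ with $x\in X_k$ is good. For a good pair, the definition of $\nu_k$ and \eqref{e:exponents} give
\[
\kappa\le r^{2-m}\sigma_k\lambda_k^{p-1}\eps_k^{-p}\,\be_k(B_{2r}(x))\le C\sigma_k\big(\lambda_k/t_k(r)\big)^{p-1}.
\]
Since $\lambda_k\le1$, it follows that
\begin{equation}\label{e:floor}
t_k(r)\le C\sigma_k^{Q-1}\to0 .
\end{equation}

We also need the points of $Z_k$ close to a good pair. Let $\cP_k$ be the set of pairs $(x,r)\in Z_k\times(0,100]$ for which there is a good pair $(x',r')$ with $|x-x'|<100r$ and $r'<100r$. It contains the good pairs, and for fixed $x$ its section is empty or an interval ending at $100$. For $(x,r)\in\cP_k$, the bound \eqref{e:floor} holds, and \eqref{e:top} and \eqref{e:good} give
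\begin{equation}\label{e:controlled}
\bE_k(x,s)\le Ct_k(s)\quad\text{for }r\le s\le R_k/101,\qquad \nu_k(\bar B_{200r}(x))\ge cr^{m-2}.
\end{equation}

Let $f_k$ be the approximation of Proposition \ref{p:all} for $T_k$ over the fixed ball $B_{4R}$, with $R=10^5$. Put
\[
w_{x,r}(X):=\eps_k^{-1/2}r^{-\alpha}\mathring f_k(x+rX)=t_k(r)^{-1/2}r^{-1}\mathring f_k(x+rX).
\]
By \eqref{e:floor} and \eqref{e:controlled}, if $(x,r)\in\cP_k$ then Proposition \ref{p:all} applies to the balls $B_r(x)$ and $B_{2r}(x)$, with $t=Ct_k(r)$. We fix the weights
\[
\varphi(X)=(1-|X|^2)_+^3,\qquad\chi(X)=6(1-|X|^2)_+^2,\qquad\text{so that}\quad D\varphi=-\chi X .
\]

\begin{lemma}\label{l:close}
Let $(x_k,r_k)\in\cP_k$. Along a subsequence, the rescaled sequence at $(x_k,r_k)$ is concentrating, and it converges to a model $w$ whose spine contains the origin. The conclusions of Lemma \ref{l:growth} hold for it. The maps $w_{x_k,r_k}$ have bounded energy in $B_2$ and converge to $w$ in $L^2(B_2)$, and $\int\varphi|Dw_{x_k,r_k}|^2\to\int\varphi|Dw|^2$.
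\end{lemma}

\begin{proof}
The first claims follow from \eqref{e:controlled} and Lemma \ref{l:growth}. The spine contains the origin because $x_k\in Z_k$. Let $\tilde f_k(X)=t_k(r_k)^{-1/2}r_k^{-1}f_k(x_k+r_kX)$. By \eqref{e:TV} and Lemma \ref{l:compact}, $|D\tilde f_k|^2\to|Dw|^2$ in $L^1(B_2)$, and suitable translates of $\tilde f_k$ converge to $w$ in measure. By the Poincar\'e inequality and the compact Sobolev embedding, they converge in $L^2(B_2)$. Removing the average preserves this convergence and does not increase $|D\tilde f_k|$. The last claim then follows from lower semicontinuity.
\end{proof}

\subsection{The Weiss energy}
For $w=w_{x,r}$ define
\begin{gather*}
D(x,r)=\int\varphi|Dw|^2,\qquad H(x,r)=\int\chi|w|^2,\qquad W=D-\alpha H,\\
P(x,r)=\int\chi\,|X\cdot Dw-\alpha w|^2 .
\end{gather*}
For a model whose spine contains the origin, $D=\alpha H$ by the outer variation formula. By homogeneity, $H=c_1\cdot\frac12\fint_{B_1}|Dw|^2$ for such a model, with $c_1=c_1(m,Q)>0$. Lemma \ref{l:close} therefore shows that $\int_{B_1}|w_{x,r}|^2$ is bounded on $\cP_k$ and that
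\begin{equation}\label{e:Wsmall}
\sup_{\cP_k}\big(|W|+|H-c_1a_k|\big)\to0 .
\end{equation}
Consequently, for $(x,r)\in\cP_k$, the map $w_{x,r}$ satisfies \eqref{e:outer} and \eqref{e:inner} with errors at most $C\varpi_k(r)$, where
\[
\varpi_k(r):=t_k(r)^\gamma+\bA_k\eps_k^{-1/2}r^{2-\alpha}.
\]
The first term is a negative power of $r$ and the second is a positive power. So \eqref{e:floor} gives
\begin{equation}\label{e:dini}
\sup_x\int_{\{r:\,(x,r)\in\cP_k\}}\varpi_k(r)\,\frac{dr}r\le C\big(\sigma_k^{\gamma(Q-1)}+\bA_k\eps_k^{-1/2}\big)\to0 .
\end{equation}

\begin{lemma}[Almost monotonicity]\label{l:weiss}
On $\cP_k$ we have
\begin{equation}\label{e:derivatives}
r\partial_rH=2W+O(\varpi_k),\qquad r\partial_rW=2P+O(\varpi_k).
\end{equation}
In particular
\begin{equation}\label{e:delta}
\delta_k:=\sup_x\int_{\{r:\,(x,r)\in\cP_k\}}P(x,r)\,\frac{dr}r\to0 .
\end{equation}
\end{lemma}

\begin{proof}
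Put $\tilde D=\int\chi\,w\cdot(X\cdot Dw)$. By \eqref{e:outer}, $\tilde D=D+O(\varpi_k)$. Since $r\partial_rw_{x,r}=X\cdot Dw-\alpha w$, we have $r\partial_rH=2\tilde D-2\alpha H$. This is the first identity. Expanding the square in $P$ also gives
\begin{equation}\label{e:square}
\int\chi|X\cdot Dw|^2=P+2\alpha W+\alpha^2H+O(\varpi_k).
\end{equation}
Next we differentiate $D$, written in the original variables, and use \eqref{e:inner} with $Y=\varphi X$:
\[
r\partial_rD=(2-m-2\alpha)D+\int\chi|X|^2|Dw|^2=2\int\chi|X\cdot Dw|^2-2\alpha D+O(\varpi_k).
\]
By \eqref{e:square}, this equals $2P+2\alpha W+O(\varpi_k)$, and the second identity follows. Integrating it and using \eqref{e:Wsmall} and \eqref{e:dini}, we get \eqref{e:delta}.
\end{proof}

\subsection{Flatness and a lower bound for the Weiss energy}
For a good pair $(x,r)$ put
\[
\bar P(x,r):=r^{2-m}\int_{\bar B_r(x)}P(x',8r)\,d\nu_k(x').
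\]
Note that $(x',8r)\in\cP_k$ for every $x'\in Z_k\cap\bar B_r(x)$.

\begin{proposition}\label{p:key}
For every good pair $(x,r)$ there is an affine $(m-2)$-plane $\Pi$ such that
\begin{equation}\label{e:flat}
\dist(x',\Pi)^2\le Cr^2\big(P(x',8r)+\bar P(x,r)\big)\qquad\text{for all }x'\in Z_k\cap\bar B_r(x).
\end{equation}
Moreover
\begin{equation}\label{e:lower}
W(x,r)\ge-C\big(P(x,8r)+\bar P(x,r)+\varpi_k(r)\big).
\end{equation}
\end{proposition}

The sign in \eqref{e:lower} comes from the following form of Wirtinger's inequality.

\begin{lemma}\label{l:wirtinger}
Let $v_0(\theta)=\sum_{\zeta^Q=e^{i\theta}}\pt{L\zeta}$ with $L$ injective. There is $\delta>0$ such that every $v\in W^{1,2}(S^1,\Iq)$ with $\etaa\circ v=0$ and $\|\cG(v,v_0)\|_{L^2}\le\delta$ satisfies $\int|\partial_\theta v|^2\ge\alpha^2\int|v|^2$.
\end{lemma}

\begin{proof}
If the inequality fails, then $v$ is bounded in $W^{1,2}$, hence in $C^{1/2}$, independently of $\delta\le1$. For small $\delta$ it is therefore uniformly close to $v_0$. The values of $v_0$ are distinct and are permuted cyclically. So $v$ is given by a single function on a circle of length $2\pi Q$, and this function has mean zero because $\etaa\circ v=0$. Wirtinger's inequality on that circle is the desired one.
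\end{proof}

\begin{proof}[Proof of Proposition \ref{p:key}]
It suffices to show that every sequence of good pairs $(x_k,r_k)$ has a subsequence along which the estimates hold with a constant independent of $k$. We pass to the rescaled sequence given by Lemma \ref{l:close}. We keep the names $\nu_k$ and $Z_k$, and write $w_k=w_{x_k,r_k}$ and $\bar P=\bar P(x_k,r_k)$. Let $V$ be the spine of the limit $w$. For $X'\in Z_k\cap\bar B_1$ put $P_{X'}=P(x_k+r_kX',8r_k)$. Since $\chi\ge c$ on $B_{1/2}$,
\begin{equation}\label{e:euler}
\int_{B_2}|(X-X')\cdot Dw_k-\alpha w_k|^2\le CP_{X'} .
\end{equation}

\emph{Step 1. Flatness.} We have $\nu_k(\bar B_1)\ge\kappa$. By Lemma \ref{l:growth}(i), the limit measure does not charge affine subspaces of dimension at most $m-3$. By compactness there is $c>0$ such that, for large $k$ and every such subspace $\Pi'$, the points of $\bar B_1$ at distance at least $c$ from $\Pi'$ have $\nu_k$-measure at least $c$. This includes the case $\Pi'=\emptyset$. By Chebyshev's inequality we can choose successively $X_0,\dots,X_{m-2}\in Z_k\cap\bar B_1$ with $P_{X_i}\le C\bar P$, each at distance at least $c$ from the affine span of the previous ones. Let $X_0+V_k$ be their affine span. Subtracting the expressions in \eqref{e:euler} gives
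\begin{equation}\label{e:tangential}
\int_{B_2}|\partial_ew_k|^2\le C\bar P\qquad\text{for all unit vectors }e\in V_k .
\end{equation}

By Lemma \ref{l:growth}(ii) the points $X_i$ approach $V$, so $V_k\to V$. The model $w$ is not invariant in any direction orthogonal to $V$. By the weak convergence of $\xii\circ w_k$, we infer that $\int_{B_2}|\partial_ew_k|^2\ge c$ for all unit vectors $e\perp V_k$. Now let $X'\in Z_k\cap\bar B_1$. By \eqref{e:euler}, $\int_{B_2}|(X'-X_0)\cdot Dw_k|^2\le C(P_{X'}+\bar P)$. Splitting $X'-X_0$ along $V_k$ and $V_k^\perp$ and using \eqref{e:tangential}, we obtain \eqref{e:flat}.

\medskip
\emph{Step 2. An inner variation.} After rotations tending to the identity we may assume $V_k=V$. Write $X=(z,y)\in V^\perp\times V$ and $z=\tau e^{i\theta}$. By \eqref{e:tangential}, and \eqref{e:euler} with $X'=0$,
\[
\cN:=\int_{B_2}|\tau\partial_\tau w_k-\alpha w_k|^2+|D_yw_k|^2\le C\big(P(x_k,8r_k)+\bar P\big).
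\]
Note also that $P(x_k,r_k)\le C\cN$. Testing \eqref{e:inner} with $Y=\varphi\,(z,0)$ gives
\[
\int\chi\tau^2|Dw_k|^2=2\int\varphi|D_yw_k|^2+2\int\chi\,(X\cdot Dw_k)\cdot(\tau\partial_\tau w_k)+O(\varpi_k).
\]
We use $\tau^2|Dw_k|^2\ge|\tau\partial_\tau w_k|^2+|\partial_\theta w_k|^2$ and $2a\cdot b-|b|^2\le|a|^2$ to deduce
\[
\int\chi|\partial_\theta w_k|^2\le2\int\varphi|D_yw_k|^2+\int\chi|X\cdot Dw_k|^2+C\varpi_k .
\]
Together with \eqref{e:square}, this yields
\begin{equation}\label{e:angular}
2\alpha W(x_k,r_k)\ge\int\chi\big(|\partial_\theta w_k|^2-\alpha^2|w_k|^2\big)-C\cN-C\varpi_k .
\end{equation}

\emph{Step 3. The bad circles.} Let $v_0(\theta)=w(e^{i\theta},0)$ and let $\delta$ be given by Lemma \ref{l:wirtinger}. On $U=\{0<\tau<1,\ |y|<1\}$ consider the measure $d\mathfrak m=\tau^{1+2\alpha}d\tau\,dy$ and the function
\[
g(\tau,y):=\Big(\int_{S^1}\cG\big(\tau^{-\alpha}w_k(\tau e^{i\theta},y),v_0(\theta)\big)^2d\theta\Big)^{1/2}.
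\]
Then $g\in W^{1,2}_{\rm loc}(U)$ and
\[
\int_U\big(\tau^2|\partial_\tau g|^2+|D_yg|^2\big)\,d\mathfrak m\le\cN,\qquad\int_Ug^2\,d\mathfrak m\le\int_{B_2}\cG(w_k,w)^2\to0 .
\]
So $h=(g-\delta/2)_+$ vanishes on at least half of $U'=U\cap\{\tau>\frac12\}$, and the Poincar\'e inequality gives $\int_{U'}h^2\,d\mathfrak m\le C\cN$. Hardy's inequality states that
\[
\int_0^1\phi^2\,\tau^{1+2\alpha}d\tau\le\frac1{(1+\alpha)^2}\int_0^1(\phi')^2\,\tau^{3+2\alpha}d\tau\qquad\text{if }\phi(1)=0 .
\]
We apply it to $h(\cdot,y)$ multiplied by a cut-off function equal to $1$ on $(0,\frac12)$, and obtain $\int_Uh^2\,d\mathfrak m\le C\cN$.

The weight $\chi$ is constant on each circle $\{\tau,y\text{ fixed}\}$. By Lemma \ref{l:wirtinger}, the circles with $g\le\delta$ give a nonnegative contribution to the integral in \eqref{e:angular}. On the other circles $\int_{S^1}|w_k|^2d\theta\le\tau^{2\alpha}(2g^2+C)\le C\tau^{2\alpha}h^2$. The integral in \eqref{e:angular} is thus at least $-C\int_Uh^2\,d\mathfrak m\ge-C\cN$, and \eqref{e:lower} follows.
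\end{proof}

\subsection{Proof of Theorem \ref{t:none}}
We use the discrete Reifenberg theorem of Naber and Valtorta \cite[Theorem 3.4]{NV}, in the form given in \cite[Theorem 1.1]{Mi}. Let $m\ge3$, let $B_{\rho_i}(x_i)\subset B_2$ be disjoint balls, and put
\[
\mu=\sum_i\rho_i^{m-2}\delta_{x_i},\qquad\beta(x,s)^2=\inf_\Pi s^{-m}\int_{B_s(x)}\dist(\cdot,\Pi)^2d\mu,
\]
where the infimum is over affine $(m-2)$-planes. Suppose that
\begin{equation}\label{e:carleson}
\int_{B_r(y)}\int_0^r\beta(x,s)^2\,\frac{ds}s\,d\mu(x)\le r^{m-2}\qquad\text{for all }B_r(y)\subset B_2 .
\end{equation}
Then $\mu(B_1)\le C_R$, where $C_R\ge1$ depends only on $m$. For $m=2$ we set $C_R=1$.

\medskip
\emph{Step 1. Stopping balls.} For $x\in X_k$ let $\rho(x)\le1$ be the infimum of the radii $r$ for which $(x,r)$ is good. By \eqref{e:floor}, $\rho(x)$ is bounded below by a positive number depending on $k$. The pair $(x,\rho(x))$ is good, since the conditions \eqref{e:good} pass to the limit as $s\downarrow\rho(x)$. They fail along a sequence $s\uparrow\rho(x)$, so at least one of the following holds:
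\begin{itemize}
\item[(I)] $\nu_k(B_{\rho(x)}(x))\le\kappa\rho(x)^{m-2}$;
\item[(II)] $a_k(x,\rho(x))\ge2a_\infty$.
\end{itemize}
The limit measures in Lemma \ref{l:close} do not charge $\partial B_1$, by Lemma \ref{l:growth}(i). Hence, uniformly in $x$,
\begin{equation}\label{e:sphere}
\nu_k(\partial B_{\rho(x)}(x))=o(1)\,\rho(x)^{m-2}.
\end{equation}
By Besicovitch's covering theorem there are finitely many disjoint balls $\bar B_{\rho_i}(x_i)$, with $x_i\in X_k$ and $\rho_i=\rho(x_i)$, such that
\begin{equation}\label{e:besicovitch}
\sum_i\nu_k(\bar B_{\rho_i}(x_i))\ge c_*/N_B,\qquad N_B=N_B(m).
\end{equation}
Let $\mu=\sum_i\rho_i^{m-2}\delta_{x_i}$, and let $\mu_s$ be the part of this sum with $\rho_i\le s$. The balls are disjoint, and each has $\nu_k$-measure at least $\kappa\rho_j^{m-2}$. So \eqref{e:dom} and \eqref{e:controlled} give
\begin{equation}\label{e:ahlfors}
(\nu_k+\mu_s)(\bar B_{3s}(x_i))\le(1+\kappa^{-1})\,\nu_k(B_{5s}(x_i))\le Cs^{m-2}\qquad\text{for }\rho_i\le s\le2 .
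\end{equation}

We claim that, for every ball $B_r(y)$ with $r\le2$,
\begin{equation}\label{e:fubini}
\sum_{\substack{x_i\in B_r(y)\\ \rho_i\le r}}\rho_i^{m-2}\int_{\rho_i}^rs^{2-m}\int_{\bar B_s(x_i)}P(x',8s)\,d(\nu_k+\mu_r)(x')\,\frac{ds}s\le C\delta_kr^{m-2}.
\end{equation}
To see this, exchange the order of integration. For fixed $x'$ and $s$, the indices involved have total weight at most $\mu_s(\bar B_s(x'))\le Cs^{m-2}$, by \eqref{e:ahlfors}. If there is such an index, then $(x',8s)\in\cP_k$ and $x'\in B_{2r}(y)$. By \eqref{e:delta}, the left hand side of \eqref{e:fubini} is at most $C\delta_k(\nu_k+\mu_r)(B_{2r}(y))$. If the sum is not empty, \eqref{e:ahlfors} bounds this by $C\delta_kr^{m-2}$.

\medskip
\emph{Step 2. Packing.} We show that
\begin{equation}\label{e:packing}
\sum_i\rho_i^{m-2}\le C_R .
\end{equation}
Let $m\ge3$. By disjointness, $\beta(x_i,s)=0$ for $s\le\rho_i$. If $\rho_i<s\le2$, then $(x_i,s)$ is good and every center $x_j\in B_s(x_i)$ has $\rho_j<s$. So \eqref{e:flat} and \eqref{e:ahlfors} give
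\[
\beta(x_i,s)^2\le Cs^{2-m}\int_{\bar B_s(x_i)}P(x',8s)\,d(\nu_k+\mu_s)(x').
\]
Since $\delta_k\to0$, \eqref{e:fubini} implies \eqref{e:carleson} for large $k$, and \eqref{e:packing} follows.

If $m=2$, there is only one ball. Otherwise $(x_i,|x_i-x_j|)$ would be a good pair for two distinct centers. After rescaling at this pair, $Z_k$ would contain a point of the unit circle. For large $k$ this contradicts Lemmas \ref{l:close} and \ref{l:growth}(ii), because the spine is $\{0\}$.

\medskip
\emph{Step 3. Balls of type} (II). For such a ball, \eqref{e:top} and \eqref{e:Wsmall} give $H(x_i,\rho_i)-H(x_i,1)\ge c_1a_\infty-o(1)$. On the other hand, by \eqref{e:derivatives}, \eqref{e:lower}, \eqref{e:dini} and \eqref{e:delta},
\[
H(x_i,\rho_i)-H(x_i,1)=-2\int_{\rho_i}^1W(x_i,s)\,\frac{ds}s+o(1)\le C\int_{\rho_i}^1\bar P(x_i,s)\,\frac{ds}s+o(1).
\]
Hence the last integral is at least $c>0$. We multiply by $\rho_i^{m-2}$, sum, and use \eqref{e:fubini} on $B_1$:
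\begin{equation}\label{e:typeII}
\sum_{\text{type (II)}}\rho_i^{m-2}\le C\delta_k\to0 .
\end{equation}

\emph{Step 4. Conclusion.} For the balls of type (I) we use \eqref{e:sphere} and \eqref{e:packing}. For those of type (II) we use \eqref{e:ahlfors} and \eqref{e:typeII}. Then \eqref{e:besicovitch} becomes
\[
c_*/N_B\le(\kappa+o(1))\,C_R+C\delta_k .
\]
Letting $k\to\infty$ gives $c_*\le\kappa N_BC_R$. None of $c_*$, $N_B$ and $C_R$ depends on $\kappa$, so this is false for small $\kappa$.\qed

\section{Proofs of the estimates}

\subsection{Proof of Theorems \ref{t:main} and \ref{t:linear}}
\emph{Step 1.} We claim that, for $T$ admissible over $B_4$ and $0<\lambda\le1$,
\begin{equation}\label{e:first}
\lambda^{p-1}\be(\{\bd>\lambda\}\cap B_1)\le C(E+\bA^2)^p .
\end{equation}
If not, there are $T_k$ and $\lambda_k\le1$ for which the left hand side exceeds $kF_k^p$, where $F_k=E_k+k\bA_k^2>0$. Put
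\[
S_k:=\sup_{B_{4r}(x)\subset B_4}\ \frac{\lambda_k^{p-1}\,\be_k(\{\bd_k>\lambda_k\}\cap B_r(x))}{r^m\,(\bE_k(x,4r)+F_k)^p}.
\]
Then $2^{-p}k\le S_k\le CF_k^{1-p}<\infty$. Choose $(x_k,r_k)$ for which the quotient is at least $S_k/2$. Rescale $B_{4r_k}(x_k)$ to $B_4$, and set $\eps_k=\bE_k(x_k,4r_k)+F_k$ and $\sigma_k=1/S_k$.

The rescaled currents satisfy $\be_k(B_4)\le C\eps_k$ and $\bA_k^2\le\eps_k/k$. The measures $\nu_k$ of Definition \ref{d:conc} satisfy $\nu_k(B_1)\ge\frac12$. They also satisfy \eqref{e:dom} with $\Lambda=1$, by the definition of $S_k$ and since $F_k\le\eps_k$. So a subsequence is concentrating, which contradicts Theorem \ref{t:none}.

\medskip
\emph{Step 2.} Let $F=E+\bA^2$, which we may assume positive, and $M=2\cdot80^m$. If $\lambda\le MF$, then \eqref{e:main} follows from $\be(B_2)\le CE$. Otherwise let $x\in B_2$ with $\bd(x)>\lambda$. Since $\bE(x,s)<MF$ for $s\in[\frac1{20},1]$, there is $r_x\le\frac1{20}$ with
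\[
\bE(x,r_x)\ge MF>\bE(x,20r_x).
\]
By Vitali's lemma there are disjoint balls $B_{r_i}(x_i)$ of this kind such that the balls $B_{5r_i}(x_i)$ cover $\{\bd>\lambda\}\cap B_2$. The first inequality gives $\sum_ir_i^m\le CE/F$. Applying \eqref{e:first} over each $B_{20r_i}(x_i)$ and summing, we obtain
\[
\lambda^{p-1}\be(\{\bd>\lambda\}\cap B_2)\le C\sum_ir_i^mF^p\le CEF^{p-1}.
\]
This is \eqref{e:main}.

By Remark \ref{r:linear}, \eqref{e:main} also holds for $\be=\frac12|Du|^2\cL^m$ and $\bA=0$, when $u$ is $\Dir$-minimizing. Apply it to $u/s$ with $\lambda=\frac12$. Chebyshev's inequality then gives Theorem \ref{t:linear}.\qed

\subsection{Proof of Corollary \ref{c:Lq}}
Again let $F=E+\bA^2>0$. By Fubini's theorem and \eqref{e:main},
\[
\int_{\{\bd\le1\}\cap B_2}\bd^{\,q}\le F^{q-1}\be(B_2)+CEF^{p-1}\int_F^\infty\lambda^{q-p-1}d\lambda,
\]
which gives \eqref{e:Lq}. By \eqref{e:density} and \eqref{e:main}, $\be(U)\le\lambda|U|+CF^p\lambda^{1-p}$ for all $\lambda\le1$. The choice $\lambda=\min\{1,F|U|^{-1/p}\}$ gives \eqref{e:strong}.\qed

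\subsection{Proof of Theorem \ref{t:approx}}
Use Theorem \ref{t:DS}(a) with $\delta=\lambda$. Each point of $B_1\setminus K$ lies in a ball $B$ with $\be(B)\ge\lambda|B|/2$. Since $16^mE<\lambda$, the radius of $B$ is less than $\frac12$, so $B\subset B_2$. The bound on $|B_1\setminus K|$ follows from \eqref{e:cover} and \eqref{e:main}.

Let $\Sigma=\R^{m+n}$ and $\lambda=E^{2\gamma_1}$. The value $\gamma_1=\frac1{3Q-1}$ solves $(1-2\gamma_1)p=1+\gamma_1$, so $|B_1\setminus K|\le CE^{1+\gamma_1}$. By the Taylor expansion of the area on $K$ and by \eqref{e:density}, the second term in \eqref{e:gamma1} is at most
\[
C\lambda E+C\lambda|B_1\setminus K|+\be(\{\bd>\lambda\}\cap B_1)\le CE^{1+\gamma_1}.
\]
Conversely, suppose that \eqref{e:gamma1} holds with an exponent $\gamma$. We may assume $\gamma<\frac12$. Then $\bd\le CE^{2\gamma}$ almost everywhere on $K$. For the currents of Remark \ref{r:sharp} this forces $|B_1\setminus K|\ge cE^{(1-2\gamma)p}$. Hence $(1-2\gamma)p\ge1+\gamma$, that is, $\gamma\le\frac1{3Q-1}$.\qed

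\section{A vertical disk: proof of Theorem \ref{t:example}}\label{s:example}

We take a holomorphic curve in a product of two surfaces, and tilt the product so that a piece of the curve projects to a point. There are three parameters: $\sigma$ small, $N$ large and $\rho$ small, chosen in this order.

\emph{Step 1. The ambient manifold.} Let $\psi$ be a smooth function which equals $1$ on $[0,1]$, vanishes on $[2,\infty)$ and is real analytic on $(1,2)$. For $w=te^{i\theta}\in\C$ put
\[
h(t)=N\psi(t/\rho)\,t^Q,\qquad k(w)=h(t)e^{iQ\theta}.
\]
The graph $\Gamma\subset\C^2$ of $k$ has the metric $(1+h'^2)\,dt^2+(t^2+Q^2h^2)\,d\theta^2$. Define $R(t)$ by
\[
\frac{R'}R=\Big(\frac{1+h'^2}{t^2+Q^2h^2}\Big)^{1/2},\qquad R(t)=t\quad\text{for }t\ge2\rho .
\]
For $t\le\rho$ we have $h'=Qh/t$, hence $R(t)=at$ with a constant $a$. Moreover $a\to1$ as $\rho\to0$. Thus $R(t)e^{i\theta}$ is a global smooth conformal coordinate on $\Gamma$.

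Let $\Sigma=\C\times\Gamma\subset\C^3$, with points $(z,w,k(w))$. With the product structure it is a K\"ahler surface. We use on $\C^3$ the orthonormal coordinates $(Z,w,Y)$, where $\bp=Z$ and, for a point $(z,w,z')$,
\[
Z=z\cos\sigma-z'\sin\sigma,\qquad Y=z\sin\sigma+z'\cos\sigma .
\]
In these coordinates $\Sigma$ is the graph of $\Psi(Z,w)=Z\tan\sigma+k(w)/\cos\sigma$. Therefore
\[
\|D\Psi\|_0\le C(\sigma+N\rho^{Q-1}),\qquad\bA\le CN\rho^{Q-2}.
\]
Since $Q\ge3$, both are as small as we wish.

\medskip
\emph{Step 2. The current.} The curve $z=a^{-Q}N\tan\sigma\,(R(t)e^{i\theta})^Q$ is holomorphic in $\Sigma$. It is calibrated by the K\"ahler form, hence area minimizing. It is parametrized by $w$, and on it
\[
Z=\zeta(t)e^{iQ\theta},\qquad\zeta(t)=N\sin\sigma\,\big(a^{-Q}R(t)^Q-\psi(t/\rho)\,t^Q\big).
\]
Thus $\zeta=0$ on $[0,\rho]$ and $|\zeta|\le CN\rho^Q$ on $[0,2\rho]$. For $|w|\ge2\rho$ we have $Z=a^{-Q}N\sin\sigma\,w^Q$ and $Y=Z\tan\sigma$.

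Let $T$ be the part of the curve with $|Z|<5$. Its boundary winds $Q$ times around $\{|Z|=5\}$, so $T$ is admissible over $B_4$. The part with $|w|\le2\rho$ has area $O(\rho^2)$. Computing the area of the rest, we find
\[
\lim_{\rho\to0}E=Q\tan^2\sigma+\frac1{16}\Big(\frac4{N\sin\sigma}\Big)^{2/Q},
\]
which is as small as we wish.

\medskip
\emph{Step 3. The excess measure.} The disk $\{|w|\le\rho\}$ projects to the origin, so $\be(\{0\})\ge\pi\rho^2$. On $(\rho,2\rho)$ the function $\zeta$ is real analytic and not constant. Hence the Jacobian $Q\zeta\zeta'/t$ of $Z$ is nonzero almost everywhere in $\{|w|>\rho\}$, and $\be$ is absolutely continuous on $B_4\setminus\{0\}$.

Finally, $\zeta$ vanishes to infinite order at $\rho$. For every integer $j\ge1$ and all small $r$, the annulus $\{\rho<t<\rho+c_jr^{1/j}\}$ therefore projects into $B_r$. It follows that $\int_{B_r}\bd\ge c_j'\,r^{1/j}$ for small $r$. By H\"older's inequality, $\bd$ cannot belong to $L^q(B_2)$ for any $q>1$.\qed

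\end{document}
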